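\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Imc}{\operatorname{Im}}
\newcommand{\Rec}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ra}{\mathrm a}
\newcommand{\rw}{\mathrm w}
\newcommand{\ha}{h_{\mathrm a}}
\newcommand{\hw}{h_{\mathrm w}}
\newcommand{\gM}{\gamma_{\mathrm M}}
\newcommand{\CH}{C_{\mathrm H}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
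\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\sh}{\mathsf h}
\newcommand{\bu}{\mathbf u}
\newcommand{\bn}{\mathbf n}
\newcommand{\br}[1]{[\![#1]\!]}

\title{\bfseries Steady Wind-Driven Waves above the Miles Threshold\\ in the Two-Phase Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study waves raised by a sheared wind in the two-dimensional, two-phase Navier--Stokes equations with gravity and surface tension. The air--water density ratio $\eps$ is small, and the kinematic viscosities $\nu_\ra$ and $\nu_\rw$ are of order $\eps$, so that wind input and viscous damping compete. We first prove that the wave mode of unit wavenumber grows at the rate $\eps\gM-2\nu_\rw+o(\eps)$, where $\gM$ is Miles's coefficient.

The main result is nonlinear. Whenever $\eps\gM>2\nu_\rw$ and two non-resonance conditions hold, the full equations have an exact steady traveling wave that is sustained by the wind. The wind need not be close to the threshold, and its curvature need not be small. The amplitude is of exact order $\nu_\ra^{2/3}$, and its limiting value satisfies an energy balance for a nonlinear viscous critical layer coupled to Rayleigh's equation. Far above the threshold, the amplitude is asymptotic to an explicit multiple of $(\mu_\ra/\mu_\rw)^{2/3}$, where $\mu_\ra$ and $\mu_\rw$ are the dynamic viscosities.
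\end{abstract}

\tableofcontents

\section{Introduction}

A wind that blows over calm water raises waves. A theory of this process should say how strong the wind must be and how large the waves become. Since the work of Jeffreys \cite{Jeffreys}, the first question has been understood as a competition between the work done by the air pressure and the viscous dissipation in the water. The second question asks at what amplitude the two come into balance.

Miles \cite{Miles57} identified a mechanism for the work of the air. A wave extracts energy from the wind $U(z)$ at the critical level $z_c$, where the wind speed equals the wave speed, provided $U''(z_c)<0$. The growth rate is proportional to the air--water density ratio $\eps\approx1.2\times10^{-3}$. B\"uhler, Shatah, Walsh, and Zeng \cite{BSWZ} proved this criterion for the two-phase Euler equations, and Liu \cite{Liu} described the spectrum for monotone flows. Li \cite{Li} extended the criterion to compressible air and showed that compressibility changes the growth rate by a relative amount of the order of the squared Mach number.

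These theorems are linear and inviscid, so they contain neither the damping nor the amplitude. The damping was included formally by Miles \cite{Miles59} and Benjamin \cite{Benjamin}, and numerically by Valenzuela \cite{Valenzuela} and Blennerhassett \cite{Blennerhassett}. The nonlinear stage was studied by matched asymptotic expansions by Reutov \cite{Reutov} and by Alexakis, Young, and Rosner \cite{AYR}. In these expansions, a growing wave rolls the air near $z_c$ into cat's eyes, mixes the vorticity there, and weakens its own energy supply. Without viscosity, exponential growth is predicted to stop at an amplitude of order $\eps^2$. Viscosity restores the vorticity gradient and lets the wave grow further.

The present paper treats the full viscous free-boundary problem. We prove the formula for the threshold, and we prove that above the threshold the wind sustains a steady wave whose amplitude is set by the nonlinear critical layer.

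\subsection{Main results}

We choose units in which the water density and the wavenumber are one. Other wavelengths follow by rescaling. With gravity $g$, surface tension $\sigma$, and water depth $\hw$, the free wave of wavenumber $n\ge1$ has the speed
\[
c_n=\bigl[(g/n+\sigma n)\tanh(n\hw)\bigr]^{1/2}.
\]
The air has density $\eps$ and depth $\ha$. We take
\begin{equation}\label{eq:scaling}
\nu_\ra=\alpha\eps,\qquad \nu_\rw=\beta\eps,\qquad \delta:=\nu_\ra^{1/3},
\end{equation}
where $\alpha,\beta>0$ are arbitrary and fixed. The dynamic viscosities are $\mu_\ra=\eps\nu_\ra$ and $\mu_\rw=\nu_\rw$. The length $\delta$ is the thickness of the viscous critical layer.

At the critical level, where $U(z_c)=c_1$, we write $S=U'(z_c)>0$ and $Q=U''(z_c)<0$. Two solutions of Rayleigh's equation enter the results. Both equal $1$ at $z=0$ and vanish at $z=\ha$, and they solve
\begin{equation}\label{eq:rayleigh}
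\hat y''-\hat y=\frac{U''\hat y}{U-c_1-\im0},
\qquad
y_\flat''-y_\flat=U''y_\flat\operatorname{p.v.}\frac1{U-c_1}.
\end{equation}
The first is Miles's solution. The second has no phase shift across the critical level. Neither vanishes at $z_c$ (Lemma~\ref{lem:outer}). Miles's coefficient is
\begin{equation}\label{eq:gM}
\gM=\frac{\pi c_1\tanh\hw}{2}\,\frac{|Q|}{S}\,|\hat y(z_c)|^2>0 .
\end{equation}
The equations of motion and Hypothesis~\ref{hyp} are stated in Section~\ref{sec:form}.

\begin{theorem}\label{thm:onset}
Assume \ref{H1}, \ref{H2}, and \ref{H4}. For all sufficiently small $\eps$, there is exactly one $c_\eps$ in the disc $|c-c_1|\le\delta^2$ for which the two-phase Navier--Stokes equations, linearized at the laminar state, have a nontrivial solution proportional to $e^{\im(x-ct)}$. Its growth rate is
\[
\Imc c_\eps=\eps\gM-2\nu_\rw+o(\eps).
\]
\end{theorem}

Thus the wave grows if $\gM>2\beta$ and decays if $\gM<2\beta$. The main theorem covers the whole range of growth.

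\begin{theorem}\label{thm:main}
Assume \ref{H1}--\ref{H4} and $\gM>2\beta$. There are $0<A_0<A_1$ and $\eps_0>0$ such that the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $\eps\in(0,\eps_0)$, the two-phase Navier--Stokes equations have a steady traveling wave, with velocity in $H^2$ and pressure in $H^1$ in each phase. Its speed is $c_1+o(1)$, and its interface satisfies
\[
\eta=A_\eps\,\nu_\ra^{2/3}\cos x+O(\eps^{5/6})\quad\text{in }H^{5/2},\qquad A_0\le A_\eps\le A_1 .
\]
\item Every sequence $\eps\to0$ has a subsequence along which $A_\eps\to A$ and the air stream function, rescaled to the critical layer, converges locally uniformly to the cat's-eye pattern $SY^2/2+P(x)$. The function $P$ is not constant. The pair $(A,P)$ solves the reduced system in Equations~\eqref{eq:layer} and \eqref{eq:match} with $t=1$, together with the energy balance in Equation~\eqref{eq:balance}.
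\item Uniformly over all such limits $A$,
\begin{equation}\label{eq:law}
\lim_{\beta\to0}\beta A^{3/2}=\frac{\CH}{4}\,|Q|\tanh\hw\,\Bigl(\frac{|y_\flat(z_c)|}{c_1S}\Bigr)^{1/2}.
\end{equation}
Here, with $\mathbf E$ the complete elliptic integral of the second kind,
\[
\CH=8\Bigl[1-\int_0^1\Bigl(\frac{\pi}{2\mathbf E(k)}-1\Bigr)\frac{\dd k}{k^2}\Bigr]\approx5.52 .
\]
\end{enumerate}
\end{theorem}

The physical amplitude $a=A\nu_\ra^{2/3}$ satisfies $a^{3/2}=(\mu_\ra/\mu_\rw)\,\beta A^{3/2}$. Equation~\eqref{eq:law} therefore says that, far above the threshold, the amplitude depends on the densities and viscosities only through the factor $(\mu_\ra/\mu_\rw)^{2/3}$. For the Poiseuille wind, which is driven by a constant pressure gradient, the hypotheses on the wind hold as soon as its maximum exceeds $c_1$ (Proposition~\ref{prop:pois}).

\subsection{Methods and relation to prior work}

The wave in Theorem~\ref{thm:main} is small, but the air flow over it is not a perturbation of the linear flow. Its cat's eyes are as wide as the viscous critical layer, and they generate all harmonics at the order of the fundamental. We use Schauder's theorem in place of a local bifurcation argument. Three facts make this possible.

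First, nonlinear transport does not contribute to the enstrophy estimate. This bounds the air vorticity for any size of the cat's eyes. Second, the velocity jump across the critical layer grows more slowly than the stream function that drives it (Lemma~\ref{lem:large}). This gives an a priori bound for the coupled harmonics at any curvature. Third, the water equations are needed only to leading order, because an exact energy identity supplies the balance between input and damping.

The equation of the nonlinear critical layer is due to Benney and Bergeron \cite{BB}, Davis \cite{Davis}, and Haberman \cite{Haberman}. The constant $\CH$ comes from that formal theory, and the role of the harmonics is discussed by Brown and Stewartson \cite{BS}. The exponent $2/3$ is the one that the formal wind-wave theories \cite{Reutov,AYR} lead one to expect. Our contribution is the proof for the Navier--Stokes equations, with the harmonics retained.

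The variational bound in Lemma~\ref{lem:energy} is of the type used for effective diffusivities by Fannjiang and Papanicolaou \cite{FP}. The basic resolvent bound in Lemma~\ref{lem:mode}, and the separation of the vorticity into a wall layer and an interior part, follow ideas of Chen, Li, Wei, and Zhang \cite{CLWZ} and of Almog and Helffer \cite{AH}. The dissipation integral is Lamb's \cite[\S348]{Lamb}.

Viscous traveling surface waves were first constructed by Leoni and Tice \cite{LT}, then for several layers by Stevenson and Tice \cite{ST} and at large amplitude by Banihashemi and Nguyen \cite{BN}. In those works, an external force or stress travels with the wave. The wind-forced waves studied in \cite{YKKD} also use a prescribed law for the air pressure. Abraham and Wheeler \cite{AW} construct roll waves driven by gravity on an incline, and Bian, Grenier, and Iooss \cite{BGI} construct traveling waves near the neutral curve of a boundary layer over a rigid wall. The steady waves with wind of Walsh, B\"uhler, and Shatah \cite{WBS} are inviscid, so no energy balance selects their amplitude. We know of no earlier existence proof for a water wave sustained against viscosity by a sheared wind.

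\subsection{Modeling assumptions and scope}

Both fluids are incompressible, and the flow is two-dimensional and periodic. The wind is maintained by a steady force that does not depend on $x$, and turbulence is not modeled. Theorem~\ref{thm:onset} concerns the wave mode and says nothing about the rest of the spectrum. We do not prove that the steady wave is unique or stable, or that the growing mode converges to it in time. We also do not exclude steady waves below the threshold.

\subsection{Outline}

Section~\ref{sec:form} formulates the problem. Section~\ref{sec:layer} analyzes the nonlinear critical layer and the reduced system. Section~\ref{sec:mode} gives estimates for one Fourier mode of the vorticity, and Section~\ref{sec:onset} uses them to prove Theorem~\ref{thm:onset}. Section~\ref{sec:est} estimates the steady flow in each phase. Section~\ref{sec:exist} proves Theorem~\ref{thm:main}, and Section~\ref{sec:ex} discusses two wind profiles.

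\section{The viscous two-phase system and its laminar states}\label{sec:form}

This section states the equations and the hypotheses. It also introduces the solutions of Rayleigh's equation that describe the air outside the critical layer.

\subsection{Equations of motion}

Let $x\in\T=\R/2\pi\mathbb Z$. The interface $\Gamma$ is the graph of a function $\eta$ of zero mean. The water occupies $-\hw<z<\eta$ and the air occupies $\eta<z<\ha$. In each phase, with $\rho_\rw=1$ and $\rho_\ra=\eps$,
\begin{equation}\label{eq:NS}
\partial_t\bu+\bu\cdot\nabla\bu+\rho^{-1}\nabla p+g\mathbf e_z=\nu\Delta\bu+F\mathbf e_x,\qquad \nabla\cdot\bu=0 .
\end{equation}
The force $F_\ra=-\nu_\ra U''(z)$ maintains the wind, and $F_\rw$ is a constant. The interface moves with the fluid, the velocity is continuous across it, and
\begin{equation}\label{eq:stress}
(\mathsf T_\rw-\mathsf T_\ra)\bn=-\sigma\kappa\bn,\qquad
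\mathsf T=-pI+2\mu\mathsf D(\bu),\qquad
\kappa=-\frac{\eta_{xx}}{(1+\eta_x^2)^{3/2}} .
\end{equation}
Here $\bn$ is the upward normal and $\mathsf D(\bu)$ is the symmetric gradient. The walls are impermeable and carry prescribed stresses,
\begin{equation}\label{eq:walls}
u_2=0,\ \ \partial_zu_1=U'(\ha)\quad\text{at }z=\ha,\qquad
u_2=0,\ \ \partial_zu_1=0\quad\text{at }z=-\hw .
\end{equation}

The system is invariant under horizontal Galilean transformations. A \emph{steady traveling wave} is a time-independent solution with $\eta\not\equiv0$. Its \emph{speed} $c$ is minus the mean of $u_1$ over the water. The constant $F_\rw$ is the pressure gradient that keeps the water from accelerating, as in a closed tank. We treat it as an unknown. The horizontal momentum balance forces
\begin{equation}\label{eq:Fw}
F_\rw=-\frac{\mu_\ra}{2\pi\hw}\int_\T U'(\eta)\dd x .
\end{equation}

\subsection{Laminar states and the vorticity formulation}

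The laminar state has $\eta=0$, the wind $U(z)$, and the drift current
\[
W(z)=\frac{\mu_\ra}{\mu_\rw}\,U'(0)\Bigl(z+\frac{z^2}{2\hw}\Bigr)=O(\eps).
\]
For a steady solution, write $\bu=(\psi_z,-\psi_x)$ and $\omega=\Delta\psi$. Set $\theta=\omega-U'(z)$ in the air and $\theta=\omega$ in the water, so that $\theta=0$ on both walls. With the head $B=p/\rho+|\bu|^2/2+gz$, Equation~\eqref{eq:NS} becomes
\begin{equation}\label{eq:head}
\nabla B=\omega\nabla\psi+\nu(\theta_z,-\theta_x)+F_\rw\mathbf e_x ,
\end{equation}
where the last term is absent in the air. On $\Gamma$ we have $\bu=q\boldsymbol\tau$, where $\boldsymbol\tau$ is the unit tangent pointing to the right. Let $\partial_\tau$ be the arclength derivative. Since $\partial_\tau\bu=(\partial_\tau q)\boldsymbol\tau-\kappa q\bn$, we have $\bn\cdot\mathsf T\bn=-p-2\mu\partial_\tau q$ and $\boldsymbol\tau\cdot\mathsf T\bn=\mu(\omega-2\kappa q)$. Thus Equation~\eqref{eq:stress} is equivalent to
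\begin{gather}
\omega_\rw=2\kappa q+\frac{\mu_\ra}{\mu_\rw}(\omega_\ra-2\kappa q),\label{eq:tang}\\
\cR:=B_\rw-\eps B_\ra-(1-\eps)\bigl(\tfrac12q^2+g\eta\bigr)+2(\mu_\rw-\mu_\ra)\partial_\tau q-\sigma\kappa=0 .\label{eq:normal}
\end{gather}
Each head is defined up to a constant, so it suffices to make $\cR$ constant.

\subsection{Hypotheses}

Set $V_0=U-c_1$, and let $r_0$ be the distribution $\operatorname{p.v.}(1/V_0)$.

\begin{hypothesis}\label{hyp}\leavevmode
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item\label{H1} The wind $U$ is $C^4$ near $[0,\ha]$, with $U(0)=0$. The constants $g$ and $\sigma$ are positive, and Equation~\eqref{eq:scaling} holds.
\item\label{H2} The function $V_0$ has exactly one zero $z_c$ in $[0,\ha]$. It lies in $(0,\ha)$, and $S>0>Q$.
\item\label{H3} We have $c_n\ne c_1$ for all $n\ge2$.
\item\label{H4} For every integer $n\ge1$, the equation $\Phi''-n^2\Phi=U''\Phi r_0$ has no nontrivial solution in $H^1_0(0,\ha)$.
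\end{enumerate}
\end{hypothesis}

Hypothesis \ref{H3} excludes Wilton ripples. Hypothesis \ref{H4} excludes neutral waves of the air layer alone. It is examined in Section~\ref{sec:ex}.

\subsection{Notation and the outer problem}

We write $f_n$ for the Fourier coefficients in $x$, $\bar f$ for the mean in $x$, and $f_{\ne}=f-\bar f$. An asterisk denotes complex conjugation, $\|\cdot\|$ is the $L^2$ norm, and $\delta_{z_c}$ is the Dirac mass at $z_c$. Constants implied by $\lesssim$ do not depend on $\eps$ or $n$.

We work on intervals $0\le y\le d$ with $|d-\ha|\lesssim\delta^2$. Functions on $[0,d]$ are identified with functions on $[0,\ha]$ by linear dilation, which changes all norms below by factors $1+O(\delta^2)$. The same convention applies in the water. Let $\mathcal H$ be the space of $G\in H^1(0,d)$ with $G(d)=0$. For $n\ne0$ and $G\in\mathcal H$, set
\[
\|G\|_n^2=\|G'\|^2+n^2\|G\|^2,\qquad \br G_n=|n|^{-1/2}\|G\|_n\ge\|G\|_\infty .
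\]
The space $\cX$ consists of the real functions on $\T\times(0,d)$ that have zero mean in $x$ and vanish at $y=d$, with
\[
\|\varphi\|_\cX^2=\sum_{n\neq0}|n|^{5/2}\|\varphi_n\|_n^2=\sum_{n\ne0}|n|^{7/2}\br{\varphi_n}_n^2<\infty .
\]
Thus $\|\varphi_x\|_\infty\lesssim\|\varphi\|_\cX$. The subspace $\cX_0$ consists of the functions that also vanish at $y=0$.

The operator $\Delta^{-1}$ is the inverse Laplacian with Dirichlet conditions. With $\sh_n(y)=\sinh(|n|(d-y))/\sinh(|n|d)$, its Green function gives
\begin{equation}\label{eq:green}
(\Delta^{-1}h)_n'(0)=-\int h_n\sh_n,\qquad
\|(\Delta^{-1}h)_n'\|_\infty\lesssim\min\bigl\{\|h_n\|_{L^1},\,|n|^{-1/2}\|h_n\|\bigr\}.
\end{equation}
Moreover, $\|(\Delta^{-1}h)_n\|_n$ is the supremum of $|\int h_nG|$ over $G\in H_0^1$ with $\|G\|_n\le1$.

A real function $V$ is \emph{admissible} if $\|V-V_0\|_{H^2}\lesssim\delta^{1/4}$. For small $\delta$, it has a single zero $y_\delta$, and $|V(y)|$ is comparable to $|y-y_\delta|$. For $\ell>0$, put $r_\ell=V/(V^2+\ell^2)$.

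\begin{lemma}\label{lem:pv}
For admissible $V$, $\ell\ge0$, and $f,G\in\mathcal H$,
\begin{equation}\label{eq:pv}
\Bigl|\int fG\,r_\ell\Bigr|\lesssim|n|^{-1/2}\|f\|_n\|G\|_n .
\end{equation}
As $\delta,\ell\to0$, $r_\ell\to r_0$ in the norm dual to $H^1$.
\end{lemma}

\begin{proof}
For $h\in C^{1/4}$, write $h=h(y_\delta)V'/V'(y_\delta)+O(\|h\|_{C^{1/4}}|y-y_\delta|^{1/4})$. The integral of $V'r_\ell$ is $\frac12\log[(V(d)^2+\ell^2)/(V(0)^2+\ell^2)]$, which is bounded. The remainder times $r_\ell$ is dominated by $C|y-y_\delta|^{-3/4}$. Hence $r_\ell$ is bounded in the dual of $C^{1/4}$ and converges weakly to $r_0$. Convergence in the norm dual to $H^1$ follows because $H^1\subset C^{1/4}$ is compact. Finally, $\|fG\|_{H^1}\lesssim|n|^{-1/2}\|f\|_n\|G\|_n$.
\end{proof}

Define $\mathsf K_0\varphi=\Delta^{-1}(U''\varphi r_0)$ and $\mathsf K_\delta\varphi=\Delta^{-1}\bigl(U''\varphi V_0/(V_0^2+\delta^2)\bigr)$.

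\begin{lemma}\label{lem:outer}
Assume \ref{H1}, \ref{H2}, and \ref{H4}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The operators $\mathsf K_\delta$ and $\mathsf K_0$ are compact on $\cX_0$, $\mathsf K_\delta\to\mathsf K_0$ in norm, and $I-\mathsf K_0$ is invertible.
\item The equation $\cG_n''-n^2\cG_n-U''\cG_nr_0=\delta_{z_c}$ has a unique solution in $H_0^1$, and $\|\cG_n\|_n\lesssim|n|^{-1/2}$. The numbers $\cK_n:=\cG_n(z_c)$ are real and even in $n$, and $|\cK_n|\lesssim1/|n|$.
\item The solutions in Equation~\eqref{eq:rayleigh} exist and are unique, and
\begin{equation}\label{eq:yhat}
\hat y(z_c)=\frac{y_\flat(z_c)}{1-\im\pi Q\cK_1/S}\ne0,\qquad
\Imc\hat y'(0)=\frac{\pi|Q|}{S}|\hat y(z_c)|^2 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
On mode $n$, the operators are compact and have norm $O(|n|^{-1/2})$, by Lemma~\ref{lem:pv} and its proof. That lemma, \ref{H4}, and the Fredholm alternative give (i), (ii), and the existence and uniqueness of $y_\flat$.

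Since $1/(V_0-\im0)=r_0+(\im\pi/S)\delta_{z_c}$, the equation for $\hat y$ is equivalent to $\hat y=y_\flat+(\im\pi Q/S)\hat y(z_c)\cG_1$. This determines $\hat y(z_c)$. The formula for $\Imc\hat y'(0)$ follows on testing the equation with $\hat y^*$.

Suppose that $y_\flat(z_c)=0$. Hardy's inequality gives $y_\flat\in H^2$, and $\xi=y_\flat/V_0\in H^1$ solves $(V_0^2\xi')'=V_0^2\xi$. Testing with $\xi$ on $(z_c,\ha)$ gives $\xi=0$ there, so $y_\flat'(z_c)=0$. Since $|y_\flat''|\lesssim|y_\flat|/|z-z_c|$, Gr\"onwall's inequality gives $y_\flat\equiv0$. This contradicts $y_\flat(0)=1$.
\end{proof}

\section{The nonlinear critical layer and the reduced system}\label{sec:layer}

In this section, we study the problem that arises in the limit $\eps\to0$. The goal is an a priori bound for all of its solutions, and the behavior of the wind input at small and large amplitude.

\subsection{The layer equation}

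Let $P\in C^1(\T)$ be real with zero mean, and let $T=SY\partial_x-P'(x)\partial_Y$ be transport by the stream function $E=SY^2/2+P(x)$. The layer equation is
\begin{equation}\label{eq:layer}
T\zeta-\zeta_{YY}=P'\quad\text{on }\T\times\R,\qquad \zeta_Y\in L^2,\quad\zeta_{\ne}\in L^2 .
\end{equation}
We call $\cD:=\|\zeta_Y\|^2$ its dissipation.

\begin{lemma}\label{lem:airy}
Let $n\ne0$ and $b\in\C$, and let $w,R\in L^2(\R)$ satisfy
\begin{equation}\label{eq:airy}
\im nSYw-w''=\im nb+R .
\end{equation}
Let $\chi\in L^2$ be even, with $\hat\chi\in L^1$ and $\chi(0)=1$. The integrals $\int w\chi(Y/L)\dd Y$ are bounded by $C(|b|+|n|^{-5/6}\|R\|)$. As $L\to\infty$, they converge to a limit $\langle w\rangle$ that does not depend on $\chi$, and
\[
\bigl|\langle w\rangle-\im\pi\sgn(n)\,b/S\bigr|\lesssim|n|^{-5/6}\|R\| .
\]
\end{lemma}

\begin{proof}
By conjugation, we may take $n>0$. The Fourier transform solves a first-order equation, whose only tempered solution is
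\[
\hat w(k)=\frac{2\pi\im b}{S}\,e^{k^3/(3nS)}\mathbf 1_{\{k<0\}}+\frac1{nS}\int_k^\infty e^{-(t^3-k^3)/(3nS)}\hat R(t)\dd t .
\]
The second term is continuous. Since $t^3-k^3\ge(t-k)^3/4$, it is bounded by $Cn^{-5/6}\|R\|$. By dominated convergence, the limit $\langle w\rangle$ is the average of $\hat w(0^+)$ and $\hat w(0^-)$.
\end{proof}

For a solution of Equation~\eqref{eq:layer}, the \emph{velocity jump} is $j=\sum_{n\ne0}\langle\zeta_n\rangle e^{\im nx}$. Lemma~\ref{lem:airy} gives
\begin{equation}\label{eq:jlin}
\bigl|j_n-\im\pi\sgn(n)P_n/S\bigr|\lesssim|n|^{-5/6}\|(P'\zeta_Y)_n\| .
\end{equation}

We compare $\zeta$ with functions that are constant on streamlines. For continuous $P\not\equiv0$ of zero mean, let $\cD_*(P)$ be the minimum of
\[
\bigl\|S|Y|F'(E)-1\bigr\|^2
\]
over the functions $F'$ that vanish for $E<\max P$. Set $\cD_*(0)=0$. Change variables from $Y$ to $E$ and minimize for each $E$. With $I(E)=\int_\T\sqrt{2(E-P)/S}\dd x$, the minimizer is $F'=2\pi/(SI)$ for $E>\max P$, and
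\begin{equation}\label{eq:Dstar}
\cD_*(P)=\lim_{E\to\infty}2\Bigl[I(E)-\frac{4\pi^2}{S}\int_{\max P}^E\frac{\dd E'}{I(E')}\Bigr].
\end{equation}
For this minimizer, $S|Y|F'(E)-1=O((1+|Y|)^{-2})$.

The function $\cD_*$ is positively homogeneous of degree $\frac12$. The competitor $F'=(2SE)^{-1/2}\mathbf 1_{\{E>2\|P\|_\infty\}}$ shows that $\cD_*(P)\lesssim\|P\|_\infty^{1/2}$. Moreover, $\cD_*$ is upper semicontinuous in the uniform norm. At $P=0$, this follows from the last bound. At $P\not\equiv0$, use the competitor $F'(E-\|\tilde P-P\|_\infty)$ for a nearby $\tilde P$ and apply dominated convergence. For $P=\pm\cos x$, the substitution $k^2=2/(E+1)$ gives $I=8\mathbf E(k)/(k\sqrt S)$, and Equation~\eqref{eq:Dstar} becomes
\begin{equation}\label{eq:Dcos}
\cD_*(\pm\cos x)=\pi\CH S^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:energy}
Every solution of Equation~\eqref{eq:layer} satisfies $\cD=\int_\T P'j\dd x$ and $\cD\le\cD_*(P)$.
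\end{lemma}

\begin{proof}
Let $v$ satisfy $v_Y,v_{\ne}\in L^2$ and $Tv=\zeta_{YY}+\lambda P'$ with $\lambda\in\{0,1\}$. Test this equation with $\chi(Y/L)v$, where $\chi\in C_c^\infty$ is even and equals one near zero. The test is justified by doing it for each Fourier mode and summing.

The term $SYv_x$ contributes zero. Since $|\bar v|\lesssim1+|Y|^{1/2}$, the norm of $v$ on the support of $\chi'(Y/L)$ is $O(L)$. The terms containing $\chi'$ are
\[
\frac1{2L}\iint P'\bigl(v_{\ne}^2+2v_{\ne}\bar v\bigr)\chi'(Y/L)
\qquad\text{and}\qquad
\frac1L\iint\zeta_Yv\,\chi'(Y/L).
\]
They tend to zero, because the $L^2$ tails of $v_{\ne}$ and $\zeta_Y$ do. Thus $\iint\zeta_Yv_Y=\lambda\lim_L\iint P'v\,\chi(Y/L)$. The choice $v=\zeta$ and Lemma~\ref{lem:airy} give the first claim.

For the second claim, we may assume $P\not\equiv0$. Let $F$ be the primitive of the minimizer that vanishes for $E\le\max P$, and set $\zeta_*=\sgn(Y)F(E)-Y$. This function is Lipschitz, $T\zeta_*=P'$, and $\partial_Y\zeta_*,\partial_x\zeta_*\in L^2$. The choice $v=\zeta-\zeta_*$ gives $\cD=\iint\zeta_Y\partial_Y\zeta_*\le\cD^{1/2}\cD_*(P)^{1/2}$.
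\end{proof}

\subsection{Large amplitudes}

For a large wave, the vorticity becomes almost odd in $Y$, and an odd vorticity produces no velocity jump. The next lemma makes this precise for any shape of $P$.

\begin{lemma}\label{lem:large}
Consider a sequence of solutions of Equation~\eqref{eq:layer} with $N:=\|P\|_{H^1}\to\infty$. Then $\|j\|=o(N)$. If $P/N\to P_\infty$ uniformly, then $N^{-1/2}\cD\to\cD_*(P_\infty)$.
\end{lemma}

\begin{proof}
Since $H^1(\T)\subset C^0$ is compact, we may assume that $P/N\to P_\infty$ uniformly. Divide $Y$ and $\zeta$ by $N^{1/2}$ and $P$ by $N$, and keep the same letters. Then $j$ is divided by $N$, $\cD$ is divided by $N^{1/2}$, and
\[
T\zeta-\lambda\zeta_{YY}=P',\qquad \lambda=N^{-3/2}\to0,\qquad\|P\|_{H^1}=1 .
\]
Let $\zeta^e$ and $\zeta^o$ be the even and odd parts of $\zeta$ in $Y$. They satisfy
\begin{equation}\label{eq:parity}
T(Y+\zeta^o)=\lambda\zeta^e_{YY},\qquad T\zeta^e=\lambda\zeta^o_{YY}.
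\end{equation}
Lemma~\ref{lem:energy} and upper semicontinuity give
\begin{equation}\label{eq:limsup}
\limsup\bigl(\|\zeta_Y^o\|^2+\|\zeta_Y^e\|^2\bigr)\le\cD_*(P_\infty).
\end{equation}

Since $\zeta^o=0$ at $Y=0$, a subsequence of $Y+\zeta^o$ converges weakly in $L^2_{\rm loc}$ to an odd function $\Omega$, and $\zeta^o_Y\rightharpoonup\Omega_Y-1$ in $L^2$. Test the first equation in \eqref{eq:parity} with $G(x,E)$, where $G\in C_c^\infty(\T\times\R)$. We have $T[G(x,E)]=SYG_x(x,E)$, so only the uniform convergence of $P$ is needed to pass to the limit. With $E$ now formed from $P_\infty$, we obtain
\[
0=\iint\Omega\,SYG_x(x,E)\dd x\dd Y=2\iint_{\{E>P_\infty(x)\}}\Omega|_{Y>0}\,G_x\dd x\dd E .
\]
Hence the function of $(x,E)$ that equals $\Omega|_{Y>0}$ for $E>P_\infty(x)$, and zero otherwise, does not depend on $x$. Call it $F(E)$. It vanishes for $E<\max P_\infty$, because $\{x:P_\infty(x)>E\}$ then has positive measure. Thus $\Omega_Y=S|Y|F'(E)$, and
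\[
\liminf\|\zeta_Y^o\|^2\ge\|\Omega_Y-1\|^2\ge\cD_*(P_\infty).
\]
Together with Equation~\eqref{eq:limsup}, this gives $\cD\to\cD_*(P_\infty)$ and $\|\zeta_Y^e\|\to0$.

It remains to bound $j$. Choose a smooth odd function $r$ with $Yr=1$ for $|Y|\ge1$ and $\int(1-Yr)\dd Y=0$. Then $1-Yr$ is the derivative of a compactly supported function, so $|\int\zeta_n^e(1-Yr)|\lesssim\|\partial_Y\zeta_n^e\|$. Test mode $n$ of the second equation in \eqref{eq:parity} with $r(Y)\chi(Y/L)$, and let $L\to\infty$. Since $\|(P'\zeta_Y^e)_n\|\lesssim\|P'\|\|\zeta^e_Y\|$, this gives
\[
|j_n|\lesssim\|\partial_Y\zeta_n^e\|+|n|^{-1}\|\zeta_Y^e\|+\lambda\|\partial_Y\zeta_n^o\| .
\]
Hence $\|j\|\lesssim\|\zeta_Y^e\|+\lambda\to0$.
\end{proof}

\subsection{The reduced system}

Let $\cK$ be the Fourier multiplier with symbol $\cK_n$, and set $b_0=c_1y_\flat(z_c)\ne0$. The \emph{reduced system} consists of Equation~\eqref{eq:layer} and the matching condition
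\begin{equation}\label{eq:match}
P=t\bigl(b_0A\cos x+Q\,\cK j\bigr),\qquad A>0,\quad 0\le t\le1 .
\end{equation}
The physical value is $t=1$. The other values occur in the fixed-point argument. The \emph{energy balance} is
\begin{equation}\label{eq:balance}
|Q|\,\cD=4\pi\beta c_1\coth(\hw)\,A^2 .
\end{equation}

\begin{proposition}\label{prop:reduced}
Solutions of the reduced system have the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For each $A_1$, the norm $\|j\|_{H^{5/6}}$ is bounded uniformly over all solutions with $A\le A_1$ and $t\in[0,1]$.
\item Along any sequence with $t=1$ and with $A\to0$ or $\cD\to0$, we have $\cD/A^2\to\pi^2c_1^2|\hat y(z_c)|^2/S$.
\item Along any sequence with $t=1$ and $A\to\infty$, we have $\cD/A^{1/2}\to\pi\CH(|b_0|/S)^{1/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\|\cK j\|_{H^1}\lesssim\|j\|$, Lemma~\ref{lem:large} and Equation~\eqref{eq:match} exclude sequences with $\|P\|_{H^1}/(1+A)\to\infty$. Thus $\|P\|_{H^1}\lesssim1+A$. For $A\le A_1$, Lemma~\ref{lem:energy} then bounds $\cD$, and Equation~\eqref{eq:jlin} gives
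\[
\|P\|_{H^{11/6}}\lesssim1+\|j\|_{H^{5/6}}\lesssim1+\|P'\|_\infty .
\]
The right side is finite and is bounded by $C(1+\|P\|_{H^{7/4}})$. Interpolation between $H^1$ and $H^{11/6}$ proves (i).

For (ii), the multiplier $\cK$ is real and even, so $\int(\cK j)'j=0$ and $\cD=-b_0A\int j\sin x\dd x$. By (i), $A\to0$ therefore implies $\cD\to0$. Let $P^{\rm lin}=c_1\Rec(\hat y(z_c)e^{\im x})$. Substitute Equation~\eqref{eq:jlin} into Equation~\eqref{eq:match}, and use $|1\mp\im\pi Q\cK_n/S|\ge1$ and Equation~\eqref{eq:yhat}. We obtain
\[
\|P-AP^{\rm lin}\|_{H^{11/6}}\lesssim\cD^{1/2}\|P'\|_\infty\lesssim\cD^{1/2}\|P\|_{H^{11/6}} .
\]
Thus $P/A\to P^{\rm lin}$ in $H^{11/6}$. Equation~\eqref{eq:jlin} and $\cD=\int P'j$ give $\cD/A^2\to(2\pi^2/S)\sum|n||P_n^{\rm lin}|^2$, which is the stated limit.

For (iii), Equation~\eqref{eq:jlin} and Lemma~\ref{lem:energy} show that $\|j\|$ is bounded when $\|P\|_{H^1}$ is. Hence $A\to\infty$ forces $\|P\|_{H^1}\to\infty$. Lemma~\ref{lem:large} gives $\|j\|=o(A)$, so $P/A\to b_0\cos x$ in $H^1$. The same lemma and Equation~\eqref{eq:Dcos} give the limit.
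\end{proof}

By Equation~\eqref{eq:gM}, the limit in (ii) equals $2\pi c_1\coth(\hw)\gM/|Q|$. If $\gM>2\beta$, we can therefore fix $0<A_0<A_1$ so that every solution with $t=1$ satisfies
\begin{equation}\label{eq:signs}
|Q|\cD-4\pi\beta c_1\coth(\hw)A^2\ \begin{cases}>0,&A\le A_0,\\<0,&A\ge A_1.\end{cases}
\end{equation}

\section{Estimates for one Fourier mode of the vorticity}\label{sec:mode}

We now return to positive viscosity and estimate the critical layer and the boundary layer at the interface. In this section, $\nu=\delta^3$.

\subsection{The critical layer}

Let $V$ be admissible, $n\ne0$, $f\in\mathcal H$, and $R\in L^2$. We consider
\begin{equation}\label{eq:mode}
\im nVw-\nu(w''-n^2w)=\im nf+R,\qquad w'(0)=w(d)=0 .
\end{equation}
Set
\[
\ell=(\nu/|n|)^{1/3}+\nu|n|,\qquad \varrho=(V^2+\ell^2)^{1/2},\qquad K=\br f_n+|n|^{-1}\ell^{-1/2}\|R\| .
\]
We will use the two lower bounds $\ell\ge\delta|n|^{-1/3}$ and $\ell\ge\nu^{1/2}=\delta^{3/2}$. We also have $\|\varrho^{-1}\|\lesssim\ell^{-1/2}$ and $\|\varrho^{-2}\|\lesssim\ell^{-3/2}$.

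\begin{lemma}\label{lem:mode}
The solution of Equation~\eqref{eq:mode} satisfies
\begin{gather}
|n|\|\varrho w\|\lesssim|n|\|f\|+\|R\|,\qquad \|w\|\lesssim\ell^{-1/2}K,\qquad \nu\|w\|_n^2\lesssim|n|K^2,\label{eq:m1}\\
\|w\|_{L^1}\lesssim\ell^{-1/4}\br f_n+|n|^{-1}\ell^{-1/2}\|R\|,\label{eq:m2}\\
\Bigl|\int wG-\int fGr_\ell\Bigr|\lesssim K\br G_n\qquad(G\in\mathcal H).\label{eq:m3}
\end{gather}
In particular, $|\Imc\int wf^*|\lesssim K\br f_n$.
\end{lemma}

\begin{proof}
Write the right side of Equation~\eqref{eq:mode} as $nh$, and set $\lambda=(\nu/|n|)^{1/3}$. Test with $w^*$ and take the real part. Then test with $Vw^*$ and take the imaginary part. This gives
\[
\lambda^3\|w'\|^2+\nu|n|\|w\|^2\le\|h\|\|w\|,\qquad
\|Vw\|^2\lesssim\|h\|^2+\lambda^3\|w'\|\|w\| .
\]
Since $|V|\gtrsim|y-y_\delta|$, we also have $\lambda\|w\|\lesssim\|Vw\|+\lambda^2\|w'\|$. Thus $N=\lambda\|w\|$ satisfies $N\lesssim\|h\|+\|h\|^{1/4}N^{3/4}+\|h\|^{1/2}N^{1/2}$. Hence $N\lesssim\|h\|$ and $\|\varrho w\|\lesssim\|h\|$, which is the first bound in \eqref{eq:m1}. The adjoint equation has the same form, so duality gives $\|w\|\lesssim\|h/\varrho\|\lesssim\ell^{-1/2}K$.

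For Equation~\eqref{eq:m2}, split $w$ into the parts produced by $f$ and by $R$. Apply the inequality $\|w\|_{L^1}\lesssim\lambda^{1/2}\|w\|+\lambda^{-1/2}\|\varrho w\|$, which holds for every $\lambda>0$. Take $\lambda=\ell^{1/2}$ for the first part and $\lambda=\ell$ for the second.

Testing Equation~\eqref{eq:mode} with $Gr_\ell$ gives the identity
\begin{equation}\label{eq:dual}
\int wG-\int fGr_\ell=\int wG\frac{\ell^2}{V^2+\ell^2}+\frac1{\im n}\int RGr_\ell-\frac\nu{\im n}\int\bigl[w'(Gr_\ell)'+n^2wGr_\ell\bigr].
\end{equation}
It holds for every $\ell>0$. We have $|r_\ell|\le\varrho^{-1}$ and $|r_\ell'|\lesssim\varrho^{-2}$. For our choice of $\ell$, every term on the right except the one with $w'$ is bounded by $CK\|G\|_\infty$. Since $\ell^3\ge\nu/|n|$ and $\ell\ge\nu^{1/2}$, the term with $w'$ is bounded by
\[
\frac{C\nu}{|n|}\|w'\|\bigl(\ell^{-3/2}\|G\|_\infty+\ell^{-1}\|G'\|\bigr)\lesssim(\nu/|n|)^{1/2}\|w'\|\,\br G_n .
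\]
Take $G=f^*$ and note that $\int|f|^2r_\ell$ is real. The energy identity then gives
\[
\nu\|w\|_n^2\le|n|\Bigl|\Imc\int wf^*\Bigr|+\|R\|\|w\|\lesssim|n|K^2+(\nu|n|)^{1/2}\|w'\|K .
\]
This proves the last bound in \eqref{eq:m1}, and Equation~\eqref{eq:m3} follows.
\end{proof}

\begin{lemma}\label{lem:limit}
Fix $n$ and let $\delta\to0$ in Equation~\eqref{eq:mode}, with $f\rightharpoonup f_\infty$ in $\mathcal H$ and $\|R\|\lesssim\delta^{1/2}$. Along a subsequence, $\delta w(y_\delta+\delta Y)\rightharpoonup w_\infty$ and $R(y_\delta+\delta Y)\rightharpoonup R_\infty$ in $L^2(\R)$, after extension by zero. The limit solves Equation~\eqref{eq:airy} with $b=f_\infty(z_c)$ and source $R_\infty$, and
\[
w\to f_\infty r_0+\langle w_\infty\rangle\delta_{z_c}\quad\text{in the norm dual to }\mathcal H .
\]
\end{lemma}

\begin{proof}
Here $K\lesssim1$, so $\|w\|\lesssim\delta^{-1/2}$ and $\|w'\|\lesssim\delta^{-3/2}$. The rescaled functions are therefore bounded in $L^2$. The limit equation follows from $\delta^{-1}V(y_\delta+\delta Y)\to SY$.

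For convergence in the dual norm, it suffices to test with a weakly convergent sequence $G\rightharpoonup G_\infty$ in $\mathcal H$. Use Equation~\eqref{eq:dual} with $\ell=L\delta$, where $L\ge1$ is fixed. The last two terms are $O(L^{-1/2})+o(1)$. By Lemma~\ref{lem:pv}, $\int fGr_\ell\to\langle r_0,f_\infty G_\infty\rangle$. The first term on the right converges to $G_\infty(z_c)\int w_\infty(1+S^2Y^2/L^2)^{-1}\dd Y$. Now let $L\to\infty$ and use Lemma~\ref{lem:airy}.
\end{proof}

\subsection{The boundary layer}

Let $v$ be real with $|v|$ comparable to $1$. Set $\Lambda_n=(n^2+\im nv/\nu)^{1/2}$ with $\Rec\Lambda_n>0$. The function $e_n(y)=\sinh(\Lambda_n(d-y))/\sinh(\Lambda_nd)$ solves $\im nve_n=\nu(e_n''-n^2e_n)$, and
\begin{equation}\label{eq:en}
|e_n|+|e_n'|/|\Lambda_n|\lesssim e^{-|\Lambda_n|y/2},\qquad
|n|+\delta^{-3/2}|n|^{1/2}\lesssim|\Lambda_n|\lesssim\delta^{-3/2}|n| .
\end{equation}
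The same bounds hold in the water, with $\nu_\rw$ in place of $\nu$ and $|y|$ in place of $y$.

Since $|\sh_n-e^{-|n|y}|\le y/d$, we have $\int e_n\sh_n=(\Lambda_n+|n|)^{-1}+O(|\Lambda_n|^{-2})$. For a function $s(x)$ of zero mean, we define the \emph{boundary layer with slip $s$} by
\begin{equation}\label{eq:thetab}
\theta^b_n=-s_n\,e_n\Big/\int e_n\sh_n .
\end{equation}
Then $\partial_y\Delta^{-1}\theta^b=s$ at $y=0$, and
\begin{equation}\label{eq:tb}
|\theta_n^b|+|\partial_y\theta^b_n|/|\Lambda_n|\lesssim|\Lambda_n||s_n|e^{-|\Lambda_n|y/2}.
\end{equation}
Testing the equation for $\theta^b_n$ with $\sh_n$ gives
\begin{equation}\label{eq:flux}
\nu\,\partial_y\theta_n^b(0)=\im n\bigl(vs_n+O(\nu|\Lambda_n||s_n|)\bigr).
\end{equation}
Hardy's inequality and Equation~\eqref{eq:green} give
\begin{equation}\label{eq:phib}
\|(\Delta^{-1}\theta^b)_n\|_n\lesssim\|y\theta_n^b\|\lesssim|\Lambda_n|^{-1/2}|s_n|,\qquad
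\|(\Delta^{-1}\theta^b)_n'\|_\infty\lesssim|s_n| .
\end{equation}

\section{The viscous Miles instability}\label{sec:onset}

In this section, we prove Theorem~\ref{thm:onset}. Let $\Phi(z)e^{\im(x-ct)}$ and $\hat\eta e^{\im(x-ct)}$ be the perturbations of the stream function and of the interface. Write $\mathcal U$ for $U$ in the air and for $W$ in the water. The linearized equations are
\begin{equation}\label{eq:OS}
\im(\mathcal U-c)\theta-\nu(\theta''-\theta)=\im\,\mathcal U''\Phi,\qquad\theta=\Phi''-\Phi,
\end{equation}
with $\Phi=\theta=0$ on the walls. At $z=0$, the kinematic condition, the continuity of velocity, and the balance of tangential stress give
\begin{equation}\label{eq:OSbc}
\Phi_\ra=\Phi_\rw=c\hat\eta,\qquad
\Phi'+\mathcal U'\hat\eta\ \text{ and }\ \mu(\theta+2c\hat\eta+\mathcal U''\hat\eta)\ \text{ are continuous}.
\end{equation}
The horizontal momentum equation gives the pressure. The balance of normal stress is then
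\begin{equation}\label{eq:disp}
\Pi_\rw-\sigma\hat\eta-\eps\Pi_\ra=0,\qquad
\Pi:=\bigl[c\Phi'+(c\,\mathcal U'-g)\hat\eta-\im\nu\theta'+2\im\nu\Phi'\bigr]_{z=0}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:onset}]
Consider any sequence $\eps\to0$ and any solutions of Equations~\eqref{eq:OS} and \eqref{eq:OSbc} with $|c-c_1|\le\delta^2$. Set $V=U-\Rec c$. Write $\theta_\ra=\theta^b+\vartheta$, where $\theta^b$ is the boundary layer with $n=1$ and $v=V(0)$, and its slip $s$ is chosen so that $\vartheta'(0)=0$. Let $N=|\hat\eta|+\|\Phi_\ra\|_{H^1}+|s|$.

\emph{The air.} The function $\vartheta$ solves Equation~\eqref{eq:mode} with $f=U''\Phi_\ra$ and $R=-\im(V-V(0))\theta^b-(\Imc c)\theta_\ra$. Equation~\eqref{eq:tb} and Lemma~\ref{lem:mode} give $\|R\|\lesssim\delta^{3/4}N+\delta^2\|\vartheta\|$ and $\|\vartheta\|\lesssim\delta^{-1/2}N+\delta^{-1}\|R\|$. Hence $\|R\|\lesssim\delta^{3/4}N$, and then $|\theta_\ra(0)|\lesssim\delta^{-3/2}N$.

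\emph{The water.} Equation~\eqref{eq:OSbc} now gives $\theta_\rw(0)=-2c\hat\eta+O(\delta^{3/2}N)$. Subtract from $\theta_\rw$ the multiple of the water layer $e_1$, with $v=-\Rec c$, that has the same value at $z=0$. Test the equation for the difference with its conjugate and take the imaginary part. Since $W$, $W''$, and $\Imc c$ are $O(\delta^2)$, we obtain $\|\theta_\rw\|\lesssim\delta^{3/4}N$. With $\sh_\rw=\sinh(z+\hw)/\sinh\hw$, it follows that $\Phi_\rw=c\hat\eta\sh_\rw+o(N)$ in $H^2$.

\emph{Solvability.} If $N=0$, these bounds show that the solution is trivial. Otherwise normalize $N=1$. Write $\Phi_\ra=\Phi^{\rm o}+\Delta^{-1}\theta^b$ with $\Phi^{\rm o}=c\hat\eta\sh_1+\Delta^{-1}\vartheta$. Apply Lemma~\ref{lem:limit}, in which $R_\infty=0$, together with Lemma~\ref{lem:airy} and Equation~\eqref{eq:phib}. Along a subsequence, $\hat\eta\to\hat\eta_\infty$, and $\Phi_\ra$ converges in $H^1$ to a solution of the first equation in \eqref{eq:rayleigh}. The limit is thus $c_1\hat\eta_\infty\hat y$. Equation~\eqref{eq:green} also gives $(\Phi^{\rm o})'(0)\to c_1\hat\eta_\infty\hat y'(0)$. By Equation~\eqref{eq:OSbc}, $s=\Phi_\ra'(0)-(\Phi^{\rm o})'(0)$ converges to a fixed multiple of $\hat\eta_\infty$. Since $N=1$, we conclude that $\hat\eta_\infty\ne0$.

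Thus $N\lesssim|\hat\eta|$ for small $\eps$, uniformly in the disc. Equations~\eqref{eq:OS} and \eqref{eq:OSbc} are two fourth-order equations with eight boundary conditions, and the solution with $\hat\eta=0$ is trivial. Hence there is a unique solution with $\hat\eta=1$, and it is holomorphic in $c$. Normal modes correspond to the zeros of the left side of Equation~\eqref{eq:disp} for this solution.

\emph{The dispersion relation.} By Equation~\eqref{eq:flux}, $-\im\nu_\ra\theta_\ra'(0)=-cs+o(1)$. Therefore
\[
\Pi_\ra=c_1^2\hat y'(0)+c_1U'(0)-g+o(1).
\]
In the water, testing both equations in \eqref{eq:OS} with $\sh_\rw$ gives the identity
\[
c\Phi_\rw'(0)-\im\nu_\rw\theta_\rw'(0)=\bigl(c^2-\im\nu_\rw\theta_\rw(0)\bigr)\coth\hw+\int(W\theta_\rw-W''\Phi_\rw)\sh_\rw .
\]
Inserting the bounds above, we find a real constant $C_1$ such that
\[
\Pi_\rw-\sigma=\bigl(c^2-c_1^2+4\im\nu_\rw c_1\bigr)\coth\hw+C_1\eps+o(\eps).
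\]
Since $|c-c_1|^2\le\delta^4=o(\eps)$, the left side of Equation~\eqref{eq:disp} equals $2c_1\coth(\hw)(c-c_1-\eps c^{(1)})+o(\eps)$, uniformly in the disc. The constant $c^{(1)}$ satisfies $\Imc c^{(1)}=\gM-2\beta$, by Equation~\eqref{eq:yhat}. Since $\eps=o(\delta^2)$, Rouch\'e's theorem gives exactly one zero, and it is $c_1+\eps c^{(1)}+o(\eps)$.
\end{proof}

\section{Estimates for the steady flow in each phase}\label{sec:est}

We now turn to the nonlinear problem. We flatten each phase by a conformal map, define a convex set of trial states, and solve a linear vorticity equation in each phase for every trial state.

\subsection{Conformal coordinates and trial states}

\begin{lemma}\label{lem:conf}
Let $\eta$ have zero mean and $\|\eta\|_{H^{5/2}}\lesssim\delta^2$. There are conformal maps $Z=X+\im z$ from $\T\times(0,d_\ra)$ onto the air and from $\T\times(-d_\rw,0)$ onto the water that send $\{y=0\}$ to $\Gamma$. In each phase,
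\[
|d-h|+\|Z-\mathrm{id}\|_{H^3}\lesssim\delta^2,
\]
where $h$ is the depth of the phase. The function $\xi=z-y$ differs by $O(\delta^4)$ in $H^2$ from the harmonic function that equals $\eta$ at $y=0$ and vanishes on the other side of the strip. The maps depend continuously on $\eta$ in the weak topologies.
\end{lemma}

\begin{proof}
Let $\xi_0$ be the unknown trace of $\xi$ at $y=0$, and set $d_\ra=\ha-\bar\xi_0$ or $d_\rw=\hw+\bar\xi_0$. Let $\xi$ be the harmonic function with trace $\xi_0$ that equals $\bar\xi_0$ on the other side. It has a periodic conjugate $X-x$, whose trace is $\mathcal C\xi_0$ for the multiplier $\mathcal C$ with symbol $\pm\im\coth(nd)$ on $n\ne0$. We must solve $\xi_0=\eta\circ(\mathrm{id}+\mathcal C\xi_0)$.

The right side maps a ball of radius $C\delta^2$ in $H^{5/2}$ into itself, and it is a contraction in $L^2$. The fixed point depends continuously on $\eta$ in $L^2$, and $\|\xi_0-\eta\|_{H^{3/2}}\lesssim\delta^4$. The resulting map $Z$ is $C^1$-close to the identity, so it is a bijection onto the phase.
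\end{proof}

From now on, $(x,y)$ are the conformal coordinates, $J=|Z'|^2$, and $\{a,b\}=a_yb_x-a_xb_y$. A function on $\Gamma$ can be parametrized by the physical abscissa or by either conformal abscissa, and we do not distinguish these in the notation. A change of parameter is bounded on $H^r$ for $0\le r\le\frac32$. It changes a function $\phi$ by $O(\delta^2\|\phi\|_{H^{3/2}})$ in $H^{1/2}$.

In these coordinates, Equation~\eqref{eq:head} keeps its form, with $\nabla X$ in place of $\mathbf e_x$. Its curl and the definition of the vorticity become
\begin{equation}\label{eq:conf}
\{\psi,\omega\}=\nu\Delta\theta,\qquad\Delta\psi=J\omega,
\end{equation}
and the surface velocity is $q=\psi_y/|Z'|$ at $y=0$.

Fix $A_0$ and $A_1$ as in Equation~\eqref{eq:signs}, and let $M$ be a constant to be chosen in Section~\ref{sec:exist}. Implied constants may now depend on $A_0$, $A_1$, and $M$. A \emph{trial state} is a tuple $(A,m,\tilde\eta,\varpi,V,\varphi,s)$ with
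\begin{equation}\label{eq:trial}
\begin{gathered}
A_0\le A\le A_1,\qquad|m-c_1|\le\delta^{1/2},\qquad\|\tilde\eta\|_{H^{5/2}}\le\delta^{5/2},\\
\|\varpi\|\le\delta^{5/2},\qquad\|\varpi\|_{H^1}\le\delta,\qquad\|V-V_0\|_{H^2}\le\delta^{1/4},\\
\|\varphi\|_\cX\le M\delta^2,\qquad\|\varphi\|_*\le\delta^{5/3},\qquad\|s\|_{H^{3/2}}\le\delta^{15/8}.
\end{gathered}
\end{equation}
Here $\tilde\eta(x)$ contains only the modes $|n|\ge2$, and $s(x)$ has zero mean. The function $\varpi$ is defined on the water strip, $\varphi\in\cX_0$, and
\[
\|\varphi\|_*^2:=\sum_{n\ne0}n^2\|\varphi_n'\|_\infty^2 .
\]
This norm controls $\|\varphi_y\|_\infty$ and $\sup_y\|\varphi_x/y\|_{L^2_x}$. The interface and the stream functions of a trial state are
\[
\eta=A\delta^2\cos x+\tilde\eta,\qquad
\psi_\ra=\int_0^yV+\varphi,\qquad
\psi_\rw=-my+\varphi_\rw,\quad\varphi_\rw=\Delta^{-1}(J\varpi).
\]

\subsection{The air}

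In this subsection, $\nu=\nu_\ra$ and $\psi=\psi_\ra$. We seek $\omega=U'(z)+\theta$ with $\theta=\theta^b+\vartheta$, where $\theta^b$ is the boundary layer with slip $s$ and $v=V(0)$. The first equation in \eqref{eq:conf} becomes
\begin{equation}\label{eq:vt}
\{\psi,\vartheta\}-\nu\Delta\vartheta=f_x+R^g-R^b,\qquad\vartheta_y|_{y=0}=0,\quad\vartheta|_{y=d}=0,
\end{equation}
where
\[
f=U''(y)(\varphi-V\xi_{\ne}),\qquad R^g=-U''(z)\{\psi,z\}-f_x,\qquad R^b=(V-V(0))\theta^b_x+\{\varphi,\theta^b\}.
\]
The transport term is skew-symmetric, because $\psi$ is constant on both boundaries. The Lax--Milgram theorem and elliptic regularity give a unique solution $\vartheta\in H^2$. We set $\cF=\Delta^{-1}(J\omega)_{\ne}$.

The right side of Equation~\eqref{eq:head} is curl-free. Its horizontal component at $y=0$ is $\nu\theta^b_y$, which has zero mean. It is therefore the gradient of a periodic function $B_\ra\in H^1$. By Equation~\eqref{eq:flux}, with a suitable additive constant,
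\begin{equation}\label{eq:Ba}
\|B_\ra|_{y=0}-V(0)s\|_{H^{1/2}}\lesssim\delta^{3/2}\|s\|_{H^{3/2}} .
\end{equation}

\begin{proposition}\label{prop:air}
Set $R=R^g-R^b-\{\varphi,\vartheta\}$. For every trial state and small $\delta$,
\begin{gather}
\|\nabla\vartheta\|\lesssim\delta^{1/2},\qquad\|\vartheta_{\ne}\|\lesssim\delta^{3/2},\qquad\|R\|\lesssim\delta^{5/2},\qquad\|R-\varphi_x\vartheta_y\|\lesssim\delta^{21/8},\label{eq:a1}\\
\|\cF\|_\cX\lesssim\delta^2,\qquad\|\cF\|_*\lesssim\delta^{7/4},\qquad\|\cF_y|_{y=0}-s\|_{H^{3/2}}\lesssim\delta^2,\label{eq:a2}\\
\|\overline{J\omega}-U'\|_{H^1}\lesssim\delta^{1/2},\qquad\|\omega|_{y=0}\|_{H^{1/2}}\lesssim1 .\label{eq:a3}
\end{gather}
\end{proposition}

\begin{proof}
\emph{The sources.} We have $\|f\|_\cX\lesssim\delta^2$. Since $\{\psi,z\}=V\xi_x-\varphi_x+\{\varphi,\xi\}$ and $\|\xi\|_{C^1}\lesssim\delta^2$, we also have $\|R^g\|\lesssim\delta^4$. Equations~\eqref{eq:en} and \eqref{eq:tb} give
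\[
\|y\theta^b_x\|\lesssim\delta^{3/4}\|s\|_{H^{3/2}},\qquad
\|\theta_x^b\|+\|y\theta_y^b\|_{L^2_yL^\infty_x}\lesssim\delta^{-3/4}\|s\|_{H^{3/2}} .
\]
Writing $\varphi_x\theta_y^b=(\varphi_x/y)(y\theta^b_y)$, we obtain
\[
\|R^b\|\lesssim\bigl(\delta^{3/4}+\delta^{-3/4}\|\varphi\|_*\bigr)\|s\|_{H^{3/2}}\lesssim\delta^{21/8}.
\]
The mean of $R^b$ is $-\partial_y\overline{\varphi_x\theta^b}$. The function $\overline{\varphi_x\theta^b}$ vanishes at both ends, and its $L^2$ norm is at most $C\|\varphi\|_*\|y\theta^b\|\lesssim\delta^4$.

\emph{The modes.} For $n\ne0$, the mode $\vartheta_n$ solves Equation~\eqref{eq:mode} with data $f_n$ and $R_n$. Let $K_n$ be the corresponding constant. Lemma~\ref{lem:mode} and the two lower bounds for $\ell$ give
\begin{equation}\label{eq:Kn}
K_n\le\br{f_n}_n+\delta^{-1/2}|n|^{-5/6}\|R_n\|,\quad
\|\vartheta_{\ne}\|\lesssim\delta^{3/2}+\delta^{-1}\|R\|,\quad
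\|\vartheta_x\|\lesssim\delta^{5/4}+\delta^{-3/2}\|R\| .
\end{equation}
On the other hand, $\|R\|\lesssim\delta^{21/8}+\delta^2\|\vartheta_y\|+\delta^{5/3}\|\vartheta_x\|$. Since $\frac53>\frac32$, the last term can be absorbed, and
\begin{equation}\label{eq:Rbound}
\|R\|\lesssim\delta^{21/8}+\delta^2\|\nabla\vartheta\| .
\end{equation}

\emph{The enstrophy estimate.} Test Equation~\eqref{eq:vt} with $\vartheta$. The transport term drops out. The last statement of Lemma~\ref{lem:mode} and Equation~\eqref{eq:Kn} give
\[
\Bigl|\iint f_x\vartheta\Bigr|\lesssim\sum_{n\ne0}|n|K_n\br{f_n}_n\lesssim\delta^4+\delta^{3/2}\|R\| .
\]
The other sources contribute at most $C\delta^4\|\nabla\vartheta\|+C\delta^{21/8}\|\vartheta_{\ne}\|$. By Equations~\eqref{eq:Kn} and \eqref{eq:Rbound},
\[
\delta^3\|\nabla\vartheta\|^2\lesssim\delta^4+\delta^{7/2}\|\nabla\vartheta\| .
\]
Hence $\|\nabla\vartheta\|\lesssim\delta^{1/2}$, $\|R\|\lesssim\delta^{5/2}$, and $\|\vartheta_x\|\lesssim\delta$. This proves Equation~\eqref{eq:a1}.

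\emph{The stream function.} We decompose
\begin{equation}\label{eq:split}
(J\omega)_{\ne}=\vartheta_{\ne}+\theta^b+H,\qquad H=\bigl(JU'(z)+(J-1)\theta\bigr)_{\ne}.
\end{equation}
Equations~\eqref{eq:m3} and \eqref{eq:pv} give
\begin{equation}\label{eq:vtG}
\Bigl|\int\vartheta_nG\Bigr|\lesssim|n|^{-1/2}(K_n+\|f_n\|_n)\|G\|_n\qquad(G\in\mathcal H).
\end{equation}
Since $\sum|n|^{5/3}K_n^2\lesssim\delta^4$, it follows that
\begin{equation}\label{eq:gain}
\sum_{n\ne0}|n|^{8/3}\|(\Delta^{-1}\vartheta)_n\|_n^2\lesssim\delta^4 .
\end{equation}
The exponent $\frac83$ exceeds the exponent $\frac52$ in the norm of $\cX$. Next, Equation~\eqref{eq:m2} gives
\[
|n|\|\vartheta_n\|_{L^1}\lesssim\delta^{-1/4}|n|^{13/12}\br{f_n}_n+\delta^{-3/4}\|R_n\|,
\]
so $\|\Delta^{-1}\vartheta_{\ne}\|_*\lesssim\delta^{7/4}$.

For the trace $-\int\vartheta_n\sh_n$, split $\sh_n$ with a fixed cutoff that equals one near $0$ and is supported in $[0,z_c/2]$. On this interval $\varrho\gtrsim1$, so the first piece is at most $C|n|^{-3/2}(|n|\|f_n\|+\|R_n\|)$ by Equation~\eqref{eq:m1}. The second piece carries an exponentially small factor in $|n|$, by Equation~\eqref{eq:vtG}. The trace is therefore $O(\delta^2)$ in $H^{3/2}$.

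The boundary layer contributes exactly $s$ to the trace. By Equation~\eqref{eq:phib},
\begin{equation}\label{eq:blsmall}
\|\Delta^{-1}\theta^b\|_\cX\lesssim\delta^{21/8},\qquad\|\Delta^{-1}\theta^b\|_*\lesssim\delta^{15/8}.
\end{equation}
Finally, $J-1$ is $O(\delta^2)$ in $H^2$ and in $L^\infty_yH^1_x$, and $\theta$ is $O(\delta^{1/2})$ in $L^2_yH^1_x$. Hence $\|H\|_{L^2_yH^1_x}\lesssim\delta^2$. By Equation~\eqref{eq:green}, $H$ contributes $O(\delta^2)$ to all three norms in Equation~\eqref{eq:a2}.

For Equation~\eqref{eq:a3}, write $\overline{J\omega}-U'=\overline{JU'(z)-U'(y)}+\bar\vartheta+\overline{(J-1)\theta}$. Then use $\|\theta^b\|_{H^1}\lesssim\delta^{-3/8}$ and $\|\theta^b|_{y=0}\|_{H^{1/2}}\lesssim\delta^{3/8}$, which follow from Equation~\eqref{eq:tb}.
\end{proof}

\begin{proposition}\label{prop:airlimit}
Consider any sequence of trial states with $\delta\to0$. Along a subsequence, the amplitudes converge to a number $A$, and $\delta^{-2}\varphi\rightharpoonup\varphi_\infty$ in $\cX_0$. Set
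\[
\Xi=A\,\sh_1(y)\cos x,\qquad\Phi=\varphi_\infty-V_0\Xi,\qquad P=\varphi_\infty(\cdot,z_c)\in C^1(\T).
\]
Along a further subsequence, there is a solution of Equation~\eqref{eq:layer} with this $P$ whose velocity jump $j$ has the following property. Each nonzero mode of $\delta^{-2}(J\omega-\theta^b)$ converges, in the norm dual to $\mathcal H$, to the corresponding mode of
\[
\omega_\infty:=\Delta(V_0\Xi)+U''\Phi r_0+Q\,j\,\delta_{z_c}.
\]
Moreover, $\delta^{-2}\cF\to\Delta^{-1}\omega_\infty$ in $\cX$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:conf}, $\delta^{-2}\xi\to\Xi$ in $H^2$. Hence $\delta^{-2}f\rightharpoonup U''\Phi$ in $\cX$, and $\delta^{-2}H\to U''\Xi+2U'\Xi_y=\Delta(V_0\Xi)$ in $L^2_yH^1_x$. Each mode $\delta^{-2}\varphi_n$ converges uniformly, and the series $\sum|n|\delta^{-2}\|\varphi_n\|_\infty$ has uniformly small tails. Thus $\delta^{-2}\varphi_x(x,y_\delta+\delta Y)\to P'(x)$ locally uniformly.

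Set $\zeta^\delta(x,Y)=[\vartheta(x,y_\delta+\delta Y)-\bar\vartheta(y_\delta)]/(Q\delta)$. By Equation~\eqref{eq:a1}, $\zeta_Y^\delta$ and $\zeta^\delta_{\ne}$ are bounded in $L^2$. Equation~\eqref{eq:vt} reads
\[
\frac V\delta\,\zeta^\delta_x-\frac{\varphi_x}{\delta^2}\,\zeta^\delta_Y-\zeta^\delta_{YY}-\delta^2\zeta^\delta_{xx}=\frac{f_x}{Q\delta^2}+O(\delta^{1/8}),
\]
with the error measured in $L^2(\mathrm dx\,\mathrm dY)$. A weak limit $\zeta$ therefore solves Equation~\eqref{eq:layer}. Lemma~\ref{lem:limit}, applied to $w=\delta^{-2}\vartheta_n$, gives $\delta^{-2}\vartheta_n\to U''\Phi_nr_0+Qj_n\delta_{z_c}$. Convergence of $\delta^{-2}\cF$ in $\cX$ follows from Equations~\eqref{eq:split}, \eqref{eq:gain}, and \eqref{eq:blsmall}.
\end{proof}

\subsection{The water}

In this subsection, $\psi=\psi_\rw$. A trial state has $\|\varphi_\rw\|_{H^2}\lesssim\delta^{5/2}$ and $\|\varphi_\rw\|_{H^3}\lesssim\delta$. Its surface velocity $q=\psi_y/|Z'|$ thus satisfies $\|q+m\|_{H^{3/2}}\lesssim\delta$. Let $\varpi_\Gamma$ be the right side of Equation~\eqref{eq:tang}, computed with this $q$ and the air vorticity above. Since $\kappa$ has zero mean in the physical abscissa, Equation~\eqref{eq:a3} gives
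\[
\|\varpi_\Gamma\|_{H^{1/2}}\lesssim\delta^2,\qquad|\bar\varpi_\Gamma|\lesssim\delta^3 .
\]
Let $\varpi^+\in H^1$ be the unique solution of
\[
\{\psi,\varpi^+\}=\nu_\rw\Delta\varpi^+,\qquad\varpi^+|_{y=0}=\varpi_\Gamma,\qquad\varpi^+|_{y=-d_\rw}=0 .
\]
Set $\varphi_\rw^+=\Delta^{-1}(J\varpi^+)$ and $q^+=(-m+\partial_y\varphi^+_\rw)/|Z'|$ at $y=0$. The field $\varpi^+\nabla\psi+\nu_\rw(\varpi^+_y,-\varpi^+_x)$ lies in $L^2$ and is curl-free. There is a unique constant $F_\rw$ for which its sum with $F_\rw\nabla X$ is the gradient of a periodic function $B_\rw$. We normalize $B_\rw$ to have zero mean.

\begin{proposition}\label{prop:water}
For every trial state and small $\delta$,
\begin{gather*}
\|\varpi^+\|\lesssim\delta^{11/4},\qquad\|\varpi^+\|_{H^1}\lesssim\delta^{5/4},\qquad\|B_\rw|_{y=0}\|_{H^{1/2}}\lesssim\delta^{11/4},\\
\|q^++m\|_{H^{3/2}}\lesssim\delta^2,\qquad
\bigl\|q^++m-m|D|\coth(\hw|D|)\,\eta\bigr\|_{H^{1/2}}\lesssim\delta^{11/4}.
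\end{gather*}
\end{proposition}

\begin{proof}
Write $\varpi^+=\varpi^0+\varpi^b+\varpi^i$, where
\[
\varpi^0=\bar\varpi_\Gamma\Bigl(1-\frac{\psi}{md_\rw}\Bigr),\qquad
\varpi^b=\sum_{n\ne0}\varpi_{\Gamma,n}\,e_n(|y|)\,e^{\im nx},
\]
and $e_n$ is the water layer with $v=-m$. We have $\{\psi,\varpi^0\}=0$ and $\|\varpi^0\|_{H^1}\lesssim\delta^3$. Equation~\eqref{eq:en} gives
\[
\|\varpi^b\|\lesssim\delta^{11/4},\qquad\|\nabla\varpi^b\|\lesssim\delta^{5/4},\qquad\|\varpi_x^b\|\lesssim\delta^2,\qquad\|y^2\varpi_y^b\|_\infty\lesssim\delta^{7/2}.
\]
Interpolating the two lower bounds for $|\Lambda_n|$ gives $|\Lambda_n|^{-3/2}\lesssim\delta^{5/4}|n|^{-13/12}$. Hence
\[
\|y\varpi_x^b\|_{L^2_yL^\infty_x}\lesssim\sum_{n\ne0}|n||\Lambda_n|^{-3/2}|\varpi_{\Gamma,n}|\lesssim\delta^{13/4}.
\]
The remainder $\varpi^i\in H_0^1$ solves $\{\psi,\varpi^i\}-\nu_\rw\Delta\varpi^i=\nu_\rw\Delta\varpi^0-\{\varphi_\rw,\varpi^b\}$. Test with $\varpi^i$, and apply Hardy's inequality to $\varpi^i/y$ and to $\partial_x\varphi_\rw/y$. We obtain
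\[
\|\nabla\varpi^i\|\lesssim\delta^3+\nu_\rw^{-1}\|\varphi_\rw\|_{H^2}\bigl(\|y\varpi^b_x\|_{L^2_yL^\infty_x}+\|y^2\varpi^b_y\|_\infty\bigr)\lesssim\delta^{11/4}.
\]
This proves the first two bounds, as well as $\|\varpi^+\|_{L^2_yH^1_x}\lesssim\delta^2$.

Since $\nabla\psi$ is bounded, $|F_\rw|+\|\nabla B_\rw\|\lesssim\|\varpi^+\|+\nu_\rw\|\nabla\varpi^+\|\lesssim\delta^{11/4}$. By Equation~\eqref{eq:green}, the trace of $\partial_y\varphi_\rw^+$ is $O(\delta^2)$ in $H^{3/2}$ and $O(\delta^{11/4})$ in $H^{1/2}$. By Lemma~\ref{lem:conf}, $|Z'|-1$ at $y=0$ is $O(\delta^2)$ in $H^{3/2}$ and equals $|D|\coth(\hw|D|)\eta+O(\delta^4)$ in $H^{1/2}$. The bounds for $q^+$ follow.
\end{proof}

\section{Existence of the steady wave}\label{sec:exist}

In this section, we prove Theorem~\ref{thm:main}. We construct a map on the trial states that contains two truncations, one for $\varphi$ and one for $A$. Schauder's theorem gives a fixed point. We then use Section~\ref{sec:layer} to show that neither truncation is active.

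\subsection{The fixed point}

Let $\cR$ be given by Equation~\eqref{eq:normal}, with the heads of Section~\ref{sec:est} and with $q=q^+$. We regard it as a function of the physical abscissa. Equation~\eqref{eq:Ba} and Proposition~\ref{prop:water} give
\begin{equation}\label{eq:Rlin}
\cR=\mathrm{const}+L_m\eta+O(\delta^{11/4})\quad\text{in }H^{1/2},
\end{equation}
where $L_m$ has the symbol $|n|\coth(|n|\hw)(m^2-c_{|n|}^2)$. By \ref{H3} and $\sigma>0$, the modulus of this symbol is at least a constant times $n^2$ for $|n|\ge2$. Write
\[
\cR=\mathrm{const}+\cR_c\cos x+\cR_s\sin x+\tilde\cR,
\]
where $\tilde\cR$ contains the modes $|n|\ge2$.

We map a trial state to $(A^+,m^+,\tilde\eta^+,\varpi^+,V^+,\varphi^+,s^+)$, with $\varpi^+$ as above. For the interface, we set
\[
\tilde\eta^+=\tilde\eta-L_m^{-1}\tilde\cR,\qquad
m^+=\Bigl(m^2-\frac{\cR_c\tanh\hw}{A\delta^2}\Bigr)^{1/2},\qquad
A^+=\min\bigl\{A_1,\max\{A_0,A+\cR_s\}\bigr\}.
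\]
For the air, let $u_\Gamma=|Z_\ra'|\,q^+$ at $y=0$, as a function of the conformal abscissa of the air. We set
\begin{gather*}
V^+(y)=\bar u_\Gamma+\int_0^y\overline{J\omega},\qquad
s^+=s+(u_\Gamma)_{\ne}-\cF_y|_{y=0},\\
\varphi^\sharp=(I-\mathsf K_\delta)^{-1}(\cF-\mathsf K_\delta\varphi),\qquad
\varphi^+=t\varphi^\sharp,\qquad t=\min\bigl\{1,\,M\delta^2/\|\varphi^\sharp\|_\cX\bigr\}.
\end{gather*}
The operator $I-\mathsf K_\delta$ has a uniformly bounded inverse by Lemma~\ref{lem:outer}.

\begin{lemma}\label{lem:schauder}
For each $M$ and all small $\delta$, this map has a fixed point.
\end{lemma}

\begin{proof}
By Equation~\eqref{eq:Rlin}, $\|\tilde\eta^+\|_{H^{5/2}}\lesssim\delta^{11/4}$ and $|m^+-c_1|\lesssim\delta^{3/4}$. Propositions~\ref{prop:air} and \ref{prop:water} give the bounds for $\varpi^+$, as well as $\|V^+-V_0\|_{H^2}\lesssim\delta^{1/2}$ and $\|s^+\|_{H^{3/2}}\lesssim\delta^2$. By Equation~\eqref{eq:green}, $\|\mathsf K_\delta\phi\|_*\lesssim\log(1/\delta)\|\phi\|_\cX$. Since $\varphi^\sharp=\cF+\mathsf K_\delta(\varphi^\sharp-\varphi)$ and $\|\varphi^\sharp\|_\cX\lesssim\delta^2$, we get $\|\varphi^+\|_*\lesssim\delta^{7/4}$. Each of these powers of $\delta$ is higher than the one required in Equation~\eqref{eq:trial}. The remaining two constraints hold by truncation. Hence the image is a trial state.

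The trial states form a closed, bounded, convex subset of a separable Hilbert space. This set is compact and metrizable in the weak topology. We check continuity at fixed $\delta$.

Along a weakly convergent sequence, the conformal maps converge weakly in $H^3$, and the fields $\nabla\psi$ converge weakly and are bounded in $L^\infty$. The vorticities $\theta$ and $\varpi^+$ are bounded in $H^1$, so subsequences converge strongly in $L^2$. In the weak formulations, the transport terms have the form $-\iint\theta\{\psi,G\}$, and they pass to the limit. Uniqueness for the linear problems identifies the limits. The other products and compositions pass to the limit by the compactness of the Sobolev embeddings. Finally, $\cF$ is bounded in $H^3$, which embeds compactly in $\cX$ for such functions, and $\mathsf K_\delta$ is compact. Thus $\varphi^\sharp$ converges strongly in $\cX$, and $t$ converges. The Schauder--Tychonoff theorem now gives a fixed point.
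\end{proof}

\subsection{Removal of the first truncation}

\begin{lemma}\label{lem:t}
There is a choice of $M$ for which every fixed point has $t=1$ when $\delta$ is small. For any sequence of fixed points with $\delta\to0$, the limit in Proposition~\ref{prop:airlimit} then solves the reduced system with $t=1$, and
\begin{equation}\label{eq:Phi}
\Delta\Phi=U''\Phi r_0+Q\,j\,\delta_{z_c},\qquad\Phi|_{y=0}=c_1A\cos x,\qquad\Phi|_{y=\ha}=0 .
\end{equation}
\end{lemma}

\begin{proof}
Take any $M$ and any sequence of fixed points with $\delta\to0$. Pass to the subsequence of Proposition~\ref{prop:airlimit}, and assume that $t$ converges. By Lemma~\ref{lem:outer}, $\delta^{-2}\varphi^\sharp$ converges strongly in $\cX$ to the solution of
\[
(I-\mathsf K_0)\varphi_\infty^\sharp=\Delta^{-1}\omega_\infty-\mathsf K_0\varphi_\infty=\Delta^{-1}\bigl[\Delta(V_0\Xi)-U''V_0\Xi\,r_0+Qj\delta_{z_c}\bigr].
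\]
Thus $\varphi_\infty^\sharp-V_0\Xi$ solves Equation~\eqref{eq:Phi}, so that
\[
\varphi^\sharp_\infty=V_0\Xi+c_1A\,y_\flat\cos x+Q\sum_{n\ne0}j_n\cG_ne^{\im nx}.
\]
Evaluating $\varphi_\infty=t\varphi_\infty^\sharp$ at $y=z_c$ gives Equation~\eqref{eq:match}. By Lemma~\ref{lem:outer}(ii) and Proposition~\ref{prop:reduced}(i),
\[
\|\varphi_\infty^\sharp\|_\cX\le C\bigl(A+\|j\|_{H^{3/4}}\bigr)\le M_0,
\]
where $M_0$ depends on $A_1$ but not on $M$. Choose $M=M_0+1$. Then $\|\varphi^\sharp\|_\cX<M\delta^2$ far along the subsequence, so $t=1$. Since the sequence was arbitrary, the lemma follows.
\end{proof}

At a fixed point with $t=1$, we have $\varphi=\cF$ and $V'=\overline{J\omega}$. Hence $\Delta\psi_\ra=J\omega$. The equations for $V(0)$ and $s$ give $\partial_y\psi_\ra=|Z_\ra'|q$ at $y=0$, so the velocity is continuous across $\Gamma$. In the water, $\varpi^+=\varpi$. In both phases the vorticity lies in $H^1$, the velocity lies in $H^2$, and Equation~\eqref{eq:head} holds with $B\in H^1$. Thus the fixed point solves Equations~\eqref{eq:NS}, \eqref{eq:walls}, and \eqref{eq:tang}. Also $\tilde\cR=0$ and $\cR_c=0$. After a constant is added to $B_\rw$, the only remaining defect is
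\[
\cR=\cR_s\sin x .
\]

\subsection{The energy balance}

\begin{lemma}\label{lem:balance}
Along the subsequences of Lemma~\ref{lem:t},
\[
\frac{\pi A\,\cR_s}{\eps\delta^2}\longrightarrow|Q|\,\cD-4\pi\beta c_1\coth(\hw)A^2 .
\]
\end{lemma}

\begin{proof}
Let $c$ be the speed and set $\mathbf v=\bu+c\,\mathbf e_x$ in the water, so that $v_1$ has zero mean. In conformal coordinates,
\begin{equation}\label{eq:uw}
u_1-\im u_2=\frac{\psi_y+\im\psi_x}{Z'}=-m+m(\xi_y+\im\xi_x)+O(\delta^{5/2})\quad\text{in }H^1 .
\end{equation}
Hence $c=m+O(\delta^2)$ and $\|\mathbf v\|_{H^1}\lesssim\delta^2$.

Multiply Equation~\eqref{eq:NS} by $\mathbf v$ and integrate over the water. The transport and gravity terms vanish, because $\bu$ is divergence-free and tangent to the boundary. The term with $F_\rw$ vanishes, because $v_1$ has zero mean. Therefore
\[
2\nu_\rw\iint|\mathsf D(\bu)|^2=\int_\Gamma\mathsf T_\rw\bn\cdot\mathbf v .
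\]
The tangential stress is $\mu_\ra(\omega_\ra-2\kappa q)=O(\delta^6)$ in $L^2(\Gamma)$, so its work is $O(\delta^8)$. The normal stress is $-p_\ra-2\mu_\ra\partial_\tau q-\sigma\kappa-\cR$, and $\mathbf v\cdot\bn$ times arclength is $-c\eta_x\dd x$. Since $\int\kappa\eta_x\dd x=0$, we obtain
\begin{equation}\label{eq:work}
\pi cA\delta^2\,\cR_s=c\int_\T p_\ra\eta_x\dd x-2\nu_\rw\iint|\mathsf D(\bu)|^2+O(\delta^8).
\end{equation}
We divide by $\eps\delta^4$, which is of order $\delta^7$, and compute the two limits.

By Equation~\eqref{eq:uw} and Lemma~\ref{lem:conf}, $\delta^{-2}\nabla\bu$ converges in $L^2$ to the velocity gradient of the stream function $c_1A\cos x\,\sinh(y+\hw)/\sinh\hw$. Direct integration gives
\begin{equation}\label{eq:lamb}
2\delta^{-4}\iint|\mathsf D(\bu)|^2\longrightarrow4\pi c_1^2\coth(\hw)A^2 .
\end{equation}

On the air side of $\Gamma$, we have $p_\ra/\eps=B_\ra-q^2/2-g\eta$ and $q=(V(0)+\varphi_y)/|Z'|$. At a fixed point, $s$ and $\varphi_y|_{y=0}$ are $O(\delta^2)$ in $H^{3/2}$. Equation~\eqref{eq:Ba} then gives
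\[
p_\ra/\eps=\mathrm{const}-V(0)(\varphi_y-s)+V(0)^2\xi_y-g\eta+o(\delta^2)\quad\text{in }L^2(\T).
\]
At $y=0$, mode $n$ of $\varphi_y-s$ equals $-\int(J\omega-\theta^b)_n\sh_n$. By Proposition~\ref{prop:airlimit}, $\delta^{-2}(\varphi_y-s)\to\partial_y\varphi_\infty$ there. Since $V(0)\to-c_1$ and $\varphi_\infty=\Phi+V_0\Xi$, we find, up to constants,
\[
\frac{p_\ra}{\eps\delta^2}\longrightarrow c_1\Phi_y+(c_1U'(0)-g)\Xi\quad\text{in }L^2(\T).
\]
Since $\Phi=c_1\Xi$ at $y=0$, it follows that $(\eps\delta^4)^{-1}\int p_\ra\eta_x\dd x\to\int\Phi_x\Phi_y|_{y=0}\dd x$.

Test mode $n$ of Equation~\eqref{eq:Phi} with $\Phi_n^*$ and take the imaginary part. This gives $-\Imc(\Phi_n^*\Phi_n')(0)=Q\Imc(P_n^*j_n)$. Multiply by $2\pi n$, sum over $n$, and use Lemma~\ref{lem:energy}. We obtain
\[
\int_\T\Phi_x\Phi_y\big|_{y=0}\dd x=-Q\int_\T P'j\dd x=|Q|\,\cD .
\]
Together with Equations~\eqref{eq:work} and \eqref{eq:lamb}, this proves the lemma.
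\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $M$ as in Lemma~\ref{lem:t}, and take a fixed point for each small $\eps$. Suppose that $\cR_s\ne0$ along a sequence $\eps\to0$. Since $A^+=A$, either $A=A_0$ and $\cR_s<0$ along a subsequence, or $A=A_1$ and $\cR_s>0$ along a subsequence. In both cases, Lemma~\ref{lem:balance} contradicts Equation~\eqref{eq:signs}.

Hence $\cR_s=0$ for all small $\eps$, and the fixed point is an exact solution. The bounds in Equation~\eqref{eq:trial} and $c=m+O(\delta^2)$ give (i).

For (ii), Lemma~\ref{lem:t} gives the reduced system, and Lemma~\ref{lem:balance} with $\cR_s=0$ gives Equation~\eqref{eq:balance}. In particular $\cD>0$, so $P\not\equiv0$ by Lemma~\ref{lem:energy}. Since $P$ has zero mean, it is not constant. Moreover,
\[
\delta^{-2}\Bigl(\psi_\ra(x,y_\delta+\delta Y)-\int_0^{y_\delta}V\Bigr)\longrightarrow\frac{SY^2}2+P(x)
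\]
locally uniformly.

For (iii), consider solutions of the reduced system with $t=1$ that satisfy Equation~\eqref{eq:balance} with $\beta\to0$. If $A$ stayed bounded along a subsequence, then $\cD\to0$ and $\cD/A^2\to0$, contrary to Proposition~\ref{prop:reduced}(ii). Hence $A\to\infty$. Substituting Proposition~\ref{prop:reduced}(iii) into Equation~\eqref{eq:balance} gives Equation~\eqref{eq:law}.
\end{proof}

\section{Poiseuille and logarithmic winds}\label{sec:ex}

In this section, we check the hypotheses on the wind for two profiles and give the size of the parameters for air and water.

\subsection{The Poiseuille wind}

Let $U=U_0(2z/\ha-z^2/\ha^2)$. Then $F_\ra$ is constant and both walls are free of stress. Equation~\eqref{eq:Fw} gives $F_\rw=-\eps F_\ra\ha/\hw$ for every $\eta$. The laminar flow and the steady wave are thus driven by the same two constant pressure gradients.

\begin{proposition}\label{prop:pois}
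For the Poiseuille wind, \ref{H2} and \ref{H4} hold whenever $U_0>c_1$.
\end{proposition}

\begin{proof}
Hypothesis \ref{H2} is immediate. In the variable $\tau=(\ha-z)/(\ha-z_c)$, the equation $\Psi''=U''\Psi r_0$ becomes $\Psi_{\tau\tau}=-2\Psi\operatorname{p.v.}(1-\tau^2)^{-1}$. It has the $H^1$ solution
\[
\Psi=\tau+\frac{1-\tau^2}2\log\Bigl|\frac{1+\tau}{1-\tau}\Bigr| .
\]
This function has a simple zero at $\tau=0$ and is positive for $\tau>0$. For $\tau>1$, positivity follows from $\operatorname{artanh}(1/\tau)<\tau/(\tau^2-1)$.

Let $\Phi$ be a real solution of the equation in \ref{H4}. Test that equation with $\Phi$, test the equation for $\Psi$ with $\Phi^2/\Psi\in H^1_0$, and subtract. The result is $\int(\Phi'-\Psi'\Phi/\Psi)^2+n^2\int\Phi^2=0$. Hence $\Phi=0$.
\end{proof}

\subsection{The logarithmic wind}

A positive multiple of $\log(1+z/z_0)$ satisfies \ref{H2} whenever $U(\ha)>c_1$. For this wind, as for any other, \ref{H4} fails only in an exceptional case.

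\begin{proposition}
Assume \ref{H1} and \ref{H2}. There is at most one real $k>0$ for which $\Phi''-k^2\Phi=U''\Phi r_0$ has a nontrivial solution in $H^1_0(0,\ha)$. Thus \ref{H4} holds unless such a number exists and is an integer.
\end{proposition}

\begin{proof}
Real solutions for two different values of $k$ are orthogonal in $L^2$. The form $\int(\Phi')^2+\langle r_0,U''\Phi^2\rangle$ is therefore negative definite on their span. This span contains a nonzero $\Phi$ with $\Phi(z_c)=0$, and this $\Phi$ lies in $H^2$ by Hardy's inequality. For it, the form equals $\int V_0^2\bigl((\Phi/V_0)'\bigr)^2\ge0$, which is a contradiction.
\end{proof}

For a water wave of length $10\,\mathrm{cm}$ in air, in units where the wavenumber and the wave speed are one, $\alpha\approx2$ and $\beta\approx0.13$. The scaling in Equation~\eqref{eq:scaling} is therefore the natural one for short wind waves. The factor in the amplitude law is $(\mu_\ra/\mu_\rw)^{2/3}\approx0.07$, whereas the inviscid scale is $\eps^2\approx10^{-6}$. These numbers indicate orders of magnitude only, because the proof gives no value for $\eps_0$ and the wind over the sea is turbulent.

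\end{document}
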